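\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{{\bf Krylov--Safonov theory for nondivergence integro-PDEs\\ built from arbitrary L\'evy operators}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\sum_{i=1}^ka_i(t,x)L_iu+f$, where the $a_i$ are measurable and lie between two positive constants and $L_1,\dots,L_k$ are arbitrary L\'evy operators. We prove that an $L^q$ ABP maximum principle and the Krylov--Safonov H\"older estimate both hold if and only if the symbols satisfy a sector condition and their total real part grows at least like a power. No ellipticity of the second order part, order, scaling, symmetry or density of the L\'evy measures is needed. As applications we obtain H\"older continuous viscosity solutions of Isaacs equations and an Evans--Krylov theorem for Bellman equations.
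\end{abstract}

\section{Introduction}

Let $L_1,\dots,L_k$ be L\'evy operators in $\mathbb R^d$,
\begin{equation}\label{eq:levy}
L_iu(x)={\rm tr}\big(A_iD^2u(x)\big)+b_i\cdot Du(x)+\int_{\R^d}\big[u(x+z)-u(x)-\one_{B_1}(z)Du(x)\cdot z\big]\nu_i(dz),
\end{equation}
where $A_i\ge0$, $b_i\in\R^d$ and $\int\min\{|z|^2,1\}\nu_i(dz)<\infty$. Fix $0<\lambda<\Lambda$. We are interested in the nondivergence integro-PDE
\begin{equation}\label{eq:linear}
\partial_tu-\sum_{i=1}^ka_i(t,x)L_iu=f,\qquad \lambda\le a_i\le\Lambda,
\end{equation}
with no regularity of the coefficients, and in the Hamilton--Jacobi--Bellman--Isaacs equation
\begin{equation}\label{eq:isaacs}
\mathcal Iu(x):=\sup_{\alpha\in\mathcal A}\inf_{\beta\in\mathcal B}\Big\{-\sum_{i=1}^ka_i^{\alpha\beta}(x)L_iu(x)+c^{\alpha\beta}(x)u(x)+f^{\alpha\beta}(x)\Big\}=0,\qquad \lambda\le a_i^{\alpha\beta}\le\Lambda.
\end{equation}
The latter describes a game in which the players control the speeds of $k$ independent L\'evy processes. Both equations are governed by the extremal operators
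\[
\M^+u:=\sum_{i=1}^k\big[\Lambda(L_iu)^+-\lambda(L_iu)^-\big],\qquad \M^-u:=-\M^+(-u).
\]
We ask for which $L_1,\dots,L_k$ the theory of Krylov and Safonov \cite{KS} holds.

H\"older estimates for nondivergence nonlocal equations go back to \cite{BL,Si,CS1}, where the model is the fractional Laplacian. Variable orders are treated in \cite{BK,Si}, kernels comparable to a radial one with a weak scaling property in \cite{KM}, and kernels of a fixed order with lower bounds on sets of positive density in \cite{SS}. Singular L\'evy measures coming from independent one-dimensional stable processes are treated in \cite{BC,Ch}. The Ishii--Lions method of \cite{BCI} needs continuous coefficients. Our starting point is the work of Mou \cite{Mou}, who allowed the nonlocal terms to have no order and proved a weak Harnack inequality, H\"older estimates and the existence of solutions. Mou and Zhang \cite{MZ} then obtained higher regularity. In these two papers the second order part is uniformly elliptic, so the jumps are negligible at small scales. If this ellipticity is dropped, the regularity has to come from the very terms that have no order, and there is in general no family of dilations adapted to the equation.

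We answer the question completely. Define the symbols $\psi_i$ by $L_ie^{\ii\xi\cdot x}=-\psi_i(\xi)e^{\ii\xi\cdot x}$ and put $\Psi:=\sum_i\Re\psi_i\ge0$. Consider the conditions
\begin{align}
|\Im\psi_i(\xi)|&\le S\big(1+\Psi(\xi)\big)&&\text{for some $S\ge1$ and all $i$, $\xi$},\tag{S}\label{S}\\
1+\Psi(\xi)&\ge c_0|\xi|^\sigma&&\text{for some $c_0,\sigma>0$ and all $\xi$}.\tag{P}\label{P}
\end{align}
We write $Q_r=(-r,0)\times B_r$ and $\HH=(-\infty,0)\times\R^d$. Differential inequalities are meant in the viscosity sense.

\begin{theorem}\label{thm:main}
For arbitrary L\'evy operators $L_1,\dots,L_k$ the following are equivalent.
\begin{itemize}
\item[(i)] Conditions \eqref{S} and \eqref{P} hold.
\item[(ii)] There are $q\in(1,\infty)$, $\gamma\in(0,1)$ and $C$ such that, for all $0\le f\in C(\bar Q_1)$ and all bounded $u\in C(\HH)$ with $\partial_tu-\M^+u\le f$ in $Q_1$, both of the following hold.
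\begin{itemize}
\item[(a)] If $u\le0$ in $\HH\setminus Q_1$, then $\sup u\le C\|f\|_{L^q(Q_1)}$.
\item[(b)] If $\partial_tu-\M^-u\ge-f$ in $Q_1$, then
$\|u\|_{C^\gamma(Q_{1/2})}\le C\big(\|u\|_{L^\infty(\HH)}+\|f\|_{L^q(Q_1)}\big)$.
\end{itemize}
\end{itemize}
Under (i), the exponents $q$ and $\gamma$ depend only on $d,k,\lambda,\Lambda,S,\sigma$.
\end{theorem}

Condition \eqref{S} is automatic if the $L_i$ are symmetric, that is, if the $\psi_i$ are real. In that case \eqref{P} is already necessary for (b) when the coefficients are constant. Thus, for symmetric operators, the H\"older estimate holds for all measurable coefficients as soon as it holds for constant ones.

Condition \eqref{P} is much weaker than a scaling condition. For example, let $r_1=1/2$, $r_{j+1}=r_j^3$ and $\nu(dz)=\sum_jr_j^{-2}\one_{(-r_j,r_j)}(z)dz$ on $\R$. The symbol is comparable to $\sum_jr_j^{-1}\min\{1,r_j^2\xi^2\}$. It satisfies \eqref{P} with $\sigma=1/2$, although it is essentially constant on each interval $[r_j^{-1},r_j^{-2}]$. We may put measures of this kind, with unrelated sequences $(r_j)$, on the coordinate axes of $\R^d$. Purely atomic L\'evy measures are allowed as well.

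\begin{remark}\label{rem:finite}
Let $\mathcal K$ be a compact set of L\'evy operators in a finite-dimensional vector space. Suppose that they are mutually comparable, in the sense that for some $\eps>0$ the operator $L'-\eps L''$ is a L\'evy operator whenever $L',L''\in\mathcal K$. Then $\mathcal K$ lies in the interior of the cone of L\'evy operators in its span, hence in the interior of a subcone with finitely many generators $L_i$. So $\mathcal K\subset\{\sum a_iL_i:\lambda\le a_i\le\Lambda\}$ for suitable $\lambda,\Lambda$. This covers the uniformly elliptic second order operators, and the L\'evy measures $|z|^{-2}(z\cdot A(t,x)z)\,\nu(dz)$ with $A$ uniformly elliptic and $\nu$ any symmetric L\'evy measure. For $\nu=|z|^{-d-s}dz$ such operators were studied in \cite{GS}.

The family cannot be left unrestricted. The ABP estimate fails for general measurable kernels comparable to that of the fractional Laplacian \cite{JX}, and for operators of variable order \cite{Fo}. We do not treat infinite-dimensional families, and in particular we do not recover the general lower order kernels of \cite{Mou}.
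\end{remark}

In Section 3 we prove a weak Harnack inequality. The usual argument combines an ABP estimate, a barrier and a covering lemma, and the last two depend on a geometry that we do not have. For the ABP estimate we use the auxiliary flow method, which was found by the AI system Astra and presented in \cite{LM}, and which also appears in \cite{HZ1}. Hao and Zhang \cite{HZ2} have extended it to kinetic processes with a symmetric stable reference measure. We run the flow generated by $\sum L_i$ and add a commutator estimate that handles nonsymmetric operators under \eqref{S}.

The main new step replaces both the barrier and the covering lemma. Given a supersolution $w$ and a potential $v$ of the operator with constant coefficients, we apply the ABP estimate for a larger ellipticity class to $v-w/\ell$, for every level $\ell\in(0,1)$. At each point the error is significant only for a few dyadic values of $\ell$. Its $q$th power is therefore integrable against $d\ell/\ell$, and this bounds $w$ from below. Enlarging the ellipticity class to gain a good term is a device known from $W^{2,\eps}$ estimates \cite{Lin}. For second order equations, a different way to avoid localization is given in \cite{Mo}.

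In Section 4 we iterate the weak Harnack inequality along a sequence of times at which the heat kernel has a doubling property. Condition \eqref{P} provides enough such times, and nothing is needed at the others. This yields Theorem \ref{thm:main}.

In Section 5 we give two applications. The first is an existence theorem. As in \cite{Ko,Mou}, the H\"older estimate takes the place of the comparison principle in Perron's method, and we make no claim of uniqueness.

\begin{theorem}\label{thm:exist}
Assume \eqref{S} and \eqref{P}. Let $a_i^{\alpha\beta},c^{\alpha\beta},f^{\alpha\beta}$ be uniformly bounded and equicontinuous in $\R^d$, with $c^{\alpha\beta}\ge c_*>0$, and let $g\in C_b(\R^d)$. Suppose that either $\Omega=\R^d$, or $\Omega$ is open and convex and the $L_i$ are symmetric. Then there is $u\in C_b(\R^d)\cap C^\gamma_{\rm loc}(\Omega)$ which is a viscosity solution of \eqref{eq:isaacs} in $\Omega$ and equals $g$ in $\Omega^c$.
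\end{theorem}

The motivation given in \cite{Mou} is the classical solvability of Bellman equations. This is known for kernels comparable to that of the fractional Laplacian \cite{CS2} and for a uniformly elliptic second order part \cite{MZ}. In the whole space it holds under \eqref{S} and \eqref{P} alone.

\begin{theorem}\label{thm:EK}
Assume \eqref{S} and \eqref{P}. Let $a^\alpha\in[\lambda,\Lambda]^k$ be constant and $\|f^\alpha\|_{C^2(\R^d)}\le1$ for $\alpha\in\mathcal A$. Then
\begin{equation}\label{eq:bellman}
u-\sup_{\alpha\in\mathcal A}\Big\{\sum_{i=1}^ka_i^\alpha L_iu+f^\alpha(x)\Big\}=0\quad\text{in }\R^d
\end{equation}
has a bounded viscosity solution. For every such solution the distributions $L_iu$ belong to $C^{\gamma'}(\R^d)$, and \eqref{eq:bellman} holds at every point. The exponent $\gamma'>0$ depends only on $d,k,\lambda,\Lambda,S,\sigma$.
\end{theorem}

Section 2 fixes the notation and recalls some facts about viscosity solutions. Sections 3--5 contain the arguments described above, and the ABP estimate is proved in the Appendix.

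\section{Notation and definitions}

We write $X=(t,x)$, $\HH_T=(-\infty,T)\times\R^d$, and
\[
L=\sum_iL_i,\qquad \psi=\sum_i\psi_i,\qquad L_a=\sum_ia_iL_i\quad(a\in\R^k).
\]
The Markov semigroups generated by $L$ and $L_i$ are $P_s$ and $P^i_s$. Let
\[
\mathsf M=\sum_i\Big(|A_i|+|b_i|+\int\min\{|z|^2,1\}\nu_i(dz)\Big).
\]
Then $\|L_i\varphi\|_\infty\le C\mathsf M\|\varphi\|_{C^2}$ and $|\psi_i|\le C\mathsf M(1+|\xi|^2)$. By dominated convergence,
\begin{equation}\label{eq:flat}
\|L_i[\zeta(\cdot/R)]\|_\infty\to0\quad\text{as }R\to\infty,\qquad\zeta\in C_b^2(\R^d).
\end{equation}

Except in the proof that (ii) implies (i), we assume \eqref{S} and \eqref{P}, and we enlarge $[\lambda,\Lambda]$ so that $\lambda\le1\le\Lambda$. A constant is \emph{structural} if it depends only on $d,k,\lambda,\Lambda,S,\sigma$. Unless stated otherwise, $C$ is structural, while $C_*$ may also depend on $c_0$ and $\mathsf M$.

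The function
\[
\rho(s):=(2\pi)^{-d}\int_{\R^d}e^{-s\Psi(\xi)}d\xi
\]
is continuous and nonincreasing, and
\begin{equation}\label{eq:rho}
C_*^{-1}\le\rho(s)\le C_*s^{-d/\sigma},\qquad0<s\le1.
\end{equation}
By Fourier inversion, $P_s\varphi(x)=\int\varphi(x+z)\pi_s(z)dz$ for a probability density $\pi_s$ with
\begin{equation}\label{eq:pi}
\|\pi_s\|_\infty\le\rho(s),\qquad\|\pi_s\|_2^2=\rho(2s).
\end{equation}

\begin{definition}
A bounded upper semicontinuous function $u$ on $\HH_T$ satisfies $cu+\partial_tu-\M^+u\le f$ in an open set $O$ in the viscosity sense if $c\varphi+\partial_t\varphi-\M^+\varphi\le f$ at $X$ whenever $X\in O$, $\varphi\in C_b^2(\HH_T)$, $\varphi\ge u$ and $\varphi(X)=u(X)$. Supersolutions, which are lower semicontinuous, and solutions of the other equations in this paper are defined in the same way.
\end{definition}

We use freely that subsolutions are preserved under maxima, under bounded locally uniform limits, and under taking the upper semicontinuous envelope of a bounded supremum; see \cite{BI,CIL}. A function $f\ge0$ on $\R^{1+d}$ is \emph{admissible} if it is upper semicontinuous and has compact support. The next lemma is standard; compare the Appendix of \cite{Mou}.

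\begin{lemma}\label{lem:visc}
\begin{itemize}
\item[(i)] Let $u$ be bounded and continuous, with a second order Taylor expansion at $X$. Then \eqref{eq:levy} defines $L_iu(X)$, and $h^{-1}(P_h^iu-u)(X)\to L_iu(X)$ as $h\to0$. Every viscosity inequality for $u$ holds at $X$ with these values.
\item[(ii)] Let $u$ be bounded, Lipschitz and semiconvex, with mollifications $u_\eps$. Then $L_iu_\eps$ is bounded below uniformly in $\eps$. Almost every point is as in (i), and at such points $\partial_tu_\eps\to\partial_tu$ and $\liminf_{\eps\to0}L_iu_\eps\ge L_iu$. In particular the distribution $L_iu$ dominates the function $L_iu$.
\item[(iii)] Let $cu+\partial_tu-\M^+u\le f$ in $\HH_T$, where $c\ge0$ is constant, and let $T'<T$. For small $\eps$ the sup-convolution $u^\eps(X)=\sup_Y\{u(Y)-|X-Y|^2/\eps\}$ is bounded, Lipschitz and semiconvex in $\HH_{T'}$. It satisfies the same inequality a.e.\ there, with $f$ replaced by
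\[
f^\eps(X)=\sup\{f(Y):|X-Y|^2\le2\eps\|u\|_\infty\}.
\]
Moreover $u^\eps\downarrow u$, and $\|f^\eps\|_q\to\|f\|_q$ if $f$ is admissible. The same holds with $\M^+$ replaced by $L_a$, for constant $a\in[\lambda,\Lambda]^k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Glue the Taylor polynomial plus $\delta|\cdot-X|^2$ near $X$ to a smooth majorant of $u$ elsewhere. This gives test functions $\varphi_n$ touching $u$ from above at $X$ with $L_i\varphi_n(X)\to L_iu(X)$. The same can be done from below, and both claims follow.

(ii) Alexandrov's theorem gives the expansion a.e. At such a point the derivatives of $u_\eps$ up to order two converge. The integrand in \eqref{eq:levy} for $u_\eps$ is bounded below by a fixed multiple of $-\min\{|z|^2,1\}$, so Fatou's lemma applies. A second use of Fatou's lemma gives the last claim.

(iii) By translation invariance $u^\eps$ satisfies the inequality in the viscosity sense. Now use (i).
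\end{proof}

\section{A weak Harnack inequality}

We start from the following maximum principle, which is proved in the Appendix.

\begin{theorem}\label{thm:ABP}
There are $q_0\ge2$ and $C$, depending only on $k,\lambda,\Lambda,S$, with the following property. Let $q\ge q_0$ and $p=q/(q-1)$, and suppose that $\rho^{p-1}\in L^1(0,1)$. Let $u$ be bounded, Lipschitz and semiconvex in $\HH_T$, and let
\[
u+\partial_tu-\M^+u\le\kappa+F\quad\text{a.e.},
\]
where $\kappa\ge0$ is constant and $F\ge0$. Then
\begin{equation}\label{eq:ABP}
\sup_{\HH_T}u\le\kappa+C\Big(\int_0^1\rho(s)^{p-1}ds\Big)^{1/p}\|F\|_{L^q(\HH_T)}.
\end{equation}
If $F$ is admissible, \eqref{eq:ABP} also holds for bounded viscosity subsolutions.
\end{theorem}

Let $\widetilde\M^+\ge\M^+$ be the maximal operator with constants $\lambda/2$ and $2\Lambda$. In Sections 3--5 we fix
\[
D:=2d/\sigma,\qquad q:=\max\{2D+2,\ q_0(k,\lambda/2,2\Lambda,S)\}.
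\]
Then $(p-1)D\le1/2$, so Theorem \ref{thm:ABP} applies to $\widetilde\M^+$, and hence to $\M^+$. We call $\tau\in(0,1]$ a \emph{regular time} if
\[
\rho(s)\le(\tau/s)^D\rho(\tau)\quad\text{for all }0<s\le\tau.
\]

\begin{lemma}\label{lem:times}
For $\eps,t_*\in(0,1)$ there are regular times $\tau_j$, $j\ge0$, with $\tau_0\le t_*$, $\tau_{j+1}\le\eps\tau_j$ and $\tau_j\ge C_*^{-1}t_*^2\eps^{2j}$.
\end{lemma}

\begin{proof}
The function $h(s)=s^D\rho(s)$ is continuous, and $C_*^{-1}s^D\le h(s)\le C_*s^{D/2}$ by \eqref{eq:rho}. Let $\tau_j$ be the smallest $s$ with $h(s)=\eps^{Dj}h(t_*)$. Then $h\le h(\tau_j)$ on $(0,\tau_j]$, so $\tau_j$ is regular. Also $\tau_{j+1}<\tau_j\le t_*$. Since $\rho$ is nonincreasing,
\[
(\tau_{j+1}/\tau_j)^D\le h(\tau_{j+1})/h(\tau_j)=\eps^D.
\]
The lower bound for $\tau_j$ follows from the two bounds for $h$.
\end{proof}

For $0<\tau\le1$ define
\[
G_\tau\phi(t,x):=\int_0^\infty\!\!\int_{\R^d}e^{-s}\pi_{\tau s}(z)\,\phi(t-\tau s,x+z)\,dz\,ds.
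\]
This is convolution with a probability density on $\R^{1+d}$, and it inverts $1+\tau(\partial_t-L)$.

We never rescale $x$, but we do rescale time. Replacing $t$ by $t/\tau$ and $L_i$ by $\tau L_i$ preserves \eqref{S} and turns $\rho(s)$ into $\rho(\tau s)$ and $G_\tau$ into $G_1$. The constants in the rest of this section do not involve $c_0$ or $\mathsf M$. We may therefore take $\tau=1$ in the proofs.

\begin{lemma}\label{lem:CZ}
If $\phi\in C_c^\infty(\R^{1+d})$ and $v=G_1\phi$, then $\sum_i\|L_iv\|_q\le C\|\phi\|_q$.
\end{lemma}

\begin{proof}
We use two known results.
\begin{itemize}
\item If $-\mathsf A$ generates a positive contraction $C_0$-semigroup on $L^r$, $1<r<\infty$, and $\mathsf A$ is invertible, then $\|\mathsf A^{\ii s}\|\le C(r,\omega)e^{\omega|s|}$ for every $\omega>\pi/2$. This follows from the transference principle of \cite{CW}; see \cite{PS}.
\item (Dore--Venni \cite{DV}; see also \cite{GiS,PS}.) Let $\mathsf A,\mathsf B$ be invertible sectorial operators on $L^q$ with commuting resolvents. If $\|\mathsf A^{\ii s}\|\le Ke^{\omega_1|s|}$ and $\|\mathsf B^{\ii s}\|\le Ke^{\omega_2|s|}$ with $\omega_1+\omega_2<\pi$, then $\|\mathsf Av\|_q\le C(q,K,\omega_1,\omega_2)\|(\mathsf A+\mathsf B)v\|_q$ on $D(\mathsf A)\cap D(\mathsf B)$.
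\end{itemize}
Fix $i$ and put
\[
\mathsf A=\tfrac12-\tfrac14(L+L_i),\qquad \mathsf B=\tfrac12+\partial_t-\big(\tfrac34L-\tfrac14L_i\big).
\]
Both $-\mathsf A$ and $-\mathsf B$ generate convolution semigroups of positive measures of mass $e^{-s/2}$ on $\R^{1+d}$, so the first result applies to them. By \eqref{S}, the symbol of $\mathsf A$ has argument at most $\omega_0=\arctan((k+1)S)<\pi/2$ in absolute value. Hence $\|\mathsf A^{\ii s}\|_{2\to2}\le e^{\omega_0|s|}$. Interpolating between $L^2$ and $L^{2q}$, and taking $\omega$ close to $\pi/2$, we obtain the hypotheses of the second result with structural constants.

Since $v\in W^{2,q}$, $(\mathsf A+\mathsf B)v=\phi$ and $\|v\|_q\le\|\phi\|_q$, we get $\|(L+L_i)v\|_q\le C\|\phi\|_q$. Summing $(L+L_i)v$ over $i$ bounds $Lv$, and the lemma follows.
\end{proof}

We now consider bounded functions $w\ge0$ which satisfy
\begin{equation}\label{eq:super}
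\partial_tw-\M^-w\ge-\kappa-f\quad\text{in }\HH_T,
\end{equation}
with a constant $\kappa\ge0$ and an admissible $f$. The size of the right-hand side at time scale $\tau$ is
\[
e_\tau:=\tau\kappa+\tau\big(\rho(\tau)/\tau\big)^{1/q}\|f\|_q.
\]
Here is the weak Harnack inequality. It is of logarithmic type, which is enough for our purposes.

\begin{theorem}\label{thm:WH}
Let $\tau$ be a regular time and let $w\ge0$ satisfy \eqref{eq:super}. Let $A\subset\{w\ge1\}$ be a Borel set of finite measure, $X\in\HH_T$ and $\eta:=G_\tau\one_A(X)>0$. Then
\[
w(X)+Ce_\tau\ge\frac\eta4\exp\Big(-C\,\frac{\rho(\tau)|A|}{\tau\,\eta^q}\Big).
\]
\end{theorem}

\begin{proof}
Take $\tau=1$ and fix $T'<T$ with $X\in\HH_{T'}$. By inner regularity we may assume that $A$ is a compact subset of $\HH_{T'}$. Let $w_\eps=-(-w)^\eps$ be the inf-convolution of $w$. Then $0\le w_\eps\uparrow w$, so $w_\eps>1/2$ on $A$ for small $\eps$. Choose $\phi\in C_c^\infty(\HH_{T'})$ with
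\[
0\le\phi\le\min\{w_\eps,\tfrac12\},\qquad\phi=\tfrac12\ \text{ on }A,\qquad\|\phi\|_q^q\le|A|.
\]
The function $v=G_1\phi$ is smooth with bounded derivatives, and $v(X)\ge\eta/2$. Define a.e.
\[
Y=\sum_i|L_iw_\eps|,\qquad Z=\sum_i|L_iv|.
\]

For $0<\ell\le1$ let $u=v-w_\eps/\ell$. We have $v+\partial_tv-Lv=\phi\le w_\eps/\ell$. By Lemma \ref{lem:visc}(iii), at a.e.\ point of $\HH_{T'}$ and for every $a\in[\lambda/2,2\Lambda]^k$,
\[
u+\partial_tu-L_au\le(L-L_a)v+\frac{L_aw_\eps-\M^-w_\eps}{\ell}+\frac{\kappa+f^\eps}\ell.
\]
We make two choices of $a$. If all $a_i=1$, the first two terms on the right add up to at most $\Lambda Y/\ell$. If $a_i=\lambda/2$ when $L_iw_\eps\ge0$ and $a_i=2\Lambda$ otherwise, they add up to at most $2\Lambda Z-\lambda Y/(2\ell)$. Therefore
\[
u+\partial_tu-\widetilde\M^+u\le F_\ell+\frac{\kappa+f^\eps}\ell,\qquad F_\ell:=\frac{\Lambda Y}\ell\,\one_{\{Y/\ell<4\Lambda Z/\lambda\}}.
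\]
Whatever the value of $Y$, we have pointwise
\begin{equation}\label{eq:levels}
\int_0^\infty F_\ell^q\,\frac{d\ell}\ell\le\frac1q\Big(\frac{4\Lambda^2Z}\lambda\Big)^q.
\end{equation}

Since $1$ is a regular time and $(p-1)D\le1/2$, we have $\int_0^1\rho^{p-1}ds\le2\rho(1)^{p-1}$. Theorem \ref{thm:ABP} for $\widetilde\M^+$ gives
\[
\frac\eta2-\frac W\ell\le C\rho(1)^{1/q}\|F_\ell\|_q,\qquad W:=w(X)+\kappa+C\rho(1)^{1/q}\|f^\eps\|_q.
\]
We raise the positive part to the power $q$ and integrate against $d\ell/\ell$. By \eqref{eq:levels} and Lemma \ref{lem:CZ},
\[
\int_0^1\Big[\Big(\frac\eta2-\frac W\ell\Big)^+\Big]^q\frac{d\ell}\ell\le C\rho(1)\|Z\|_q^q\le C\rho(1)|A|.
\]
If $W<\eta/4$, the interval $4W/\eta<\ell<1$ contributes at least $(\eta/4)^q\log(\eta/(4W))$ to the left side. So in every case $W\ge\frac\eta4\exp(-C\rho(1)|A|\eta^{-q})$. Now let $\eps\to0$.
\end{proof}

The role of cylinders will be played by the special function
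\[
\chi_\tau(t,x):=\frac{t^2}{\tau^2+t^2}+\frac1{(2\pi)^d\rho(\tau)}\int_{\R^d}(1-\cos x\cdot\xi)\,e^{-\tau\Psi(\xi)/4}d\xi.
\]
By \eqref{P} and \eqref{eq:rho}, $\chi_\tau$ is smooth, it is bounded together with its derivatives, and
\begin{equation}\label{eq:chi-eucl}
0\le\chi_\tau(X)\le C_*\tau^{-N}|X|^2,\qquad N:=2+(d+2)/\sigma.
\end{equation}

\begin{lemma}\label{lem:special}
Let $\tau$ be a regular time. Then $|\partial_t\chi_\tau|+\sum_i|L_i\chi_\tau|\le C/\tau$. Moreover there are a structural $c_1>0$ and a Borel set $E\subset\HH$ such that $\rho(\tau)|E|\le\tau$, $G_\tau\one_E(0)\ge c_1$, and
\begin{equation}\label{eq:Gcont}
|G_\tau\one_A(X)-G_\tau\one_A(0)|\le C\chi_\tau(X)^{1/2}\quad\text{for all $X$ and all Borel sets }A\subset E.
\end{equation}
\end{lemma}

\begin{proof}
Take $\tau=1$. We have $|\psi_i|\le C(1+\Psi)$ by \eqref{S}, and
\begin{equation}\label{eq:moment}
\int(1+\Psi)^2e^{-\Psi/4}d\xi\le C\rho(1/8)\le C\rho(1).
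\end{equation}
This gives the first claim.

Let $E_s=\{z:\pi_s(z)\ge\rho(1)/2\}$ and $E=\{(-s,z):\frac14<s<\frac12,\ z\in E_s\}$. Then $|E_s|\le2/\rho(1)$, so $\rho(1)|E|\le1$. For $\frac14<s<\frac12$, \eqref{eq:pi} gives
\[
\rho(1)\le\int\pi_s^2\le\frac{\rho(1)}2+4^D\rho(1)\int_{E_s}\pi_s.
\]
Hence $\int_{E_s}\pi_s\ge4^{-D}/2$, and $G_1\one_E(0)\ge c_1$.

Inequality \eqref{eq:Gcont} is trivial if $|t|>1/8$. If $|t|\le1/8$, then
\[
G_1\one_A(X)-G_1\one_A(0)=\int_{1/4}^{1/2}\!\!\int\big[e^{-s-t}\pi_{s+t}(z-x)-e^{-s}\pi_s(z)\big]\one_A(-s,z)\,dz\,ds.
\]
The Fourier transform in $z$ of the bracket has modulus
\[
\big|e^{-(s+t)(1+\psi)}e^{\ii x\cdot\xi}-e^{-s(1+\psi)}\big|\le e^{-\Psi/8}\big(|t|\,|1+\psi|+|e^{\ii x\cdot\xi}-1|\big).
\]
By Plancherel's theorem and \eqref{eq:moment}, the square of the $L^2$ norm of the bracket is at most $C\rho(1)\chi_1(X)$. Since $\rho(1)|A|\le1$, the Cauchy--Schwarz inequality gives \eqref{eq:Gcont}.
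\end{proof}

\begin{corollary}\label{cor:growth}
For each $n\ge1$ there is $\delta\in(0,1)$, depending only on $n$ and structural constants, with the following property. Let $\tau$ be a regular time and $T>0$. Let $w_1,\dots,w_n\ge0$ satisfy \eqref{eq:super}, and put $\mathcal N=\{\max_iw_i<1\}$. If $e_\tau\le\delta$ and $G_\tau\one_{\mathcal N}(0)\le\delta$, then for some $i$
\[
w_i+\chi_\tau\ge\delta\quad\text{in }\HH_T.
\]
\end{corollary}

\begin{proof}
If $\delta\le c_1/2$, then for some $i$ the set $A=E\cap\{w_i\ge1\}$ satisfies $G_\tau\one_A(0)\ge c_1/(2n)$. Let $\chi_\tau(X)<\delta$. For small $\delta$, \eqref{eq:Gcont} gives $G_\tau\one_A(X)\ge c_1/(4n)$. Theorem \ref{thm:WH} then gives $w_i(X)\ge c_2-C\delta$, where $c_2>0$ does not depend on $\delta$. This is at least $\delta$ when $\delta$ is small.
\end{proof}

\section{H\"older estimates}

We state the iteration for several subsolutions tied together by a monotone relation, in the spirit of Evans \cite{Ev}. Sequences are needed only for Theorem \ref{thm:EK}. In Lemma \ref{lem:iter} the constants may also depend on $n$.

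\begin{lemma}\label{lem:iter}
Let $H:\R^n\to\R$ satisfy
\begin{equation}\label{eq:H}
\lambda\sum_iz_i\le H(y+z)-H(y)\le\Lambda\sum_iz_i,\qquad y\in\R^n,\ z\in[0,\infty)^n.
\end{equation}
Let $T>0$ and let $f$ be admissible with $\|f\|_q\le1$. Suppose that the components of $v^m:\HH_T\to[-1,1]^n$, $m\in\mathbb N$, satisfy $\partial_tv_i^m-\M^+v_i^m\le1+f$ in $\HH_T$, and that
\begin{equation}\label{eq:relation}
\limsup_{m\to\infty}H(v^m(t,x))\le|x|\quad\text{a.e.\ in }\HH_T.
\end{equation}
Then there is $y\in\R^n$ with $H(y)\le0$ such that
\[
\liminf_{m\to\infty}v_i^m(X)\le y_i+C_*|X|^\gamma\quad\text{for all $i$ and all }X\in\HH_T.
\]
The exponent $\gamma\in(0,1)$ depends only on $n$ and structural constants.
\end{lemma}

\begin{proof}
Take $\delta$ from Corollary \ref{cor:growth} and let $\theta=1-\lambda\delta/(4n\Lambda)\in[\frac34,1)$. Let $\tau_j$ be given by Lemma \ref{lem:times}, with $\eps\le1/4$ and $t_*$ to be chosen. Put $\Xi_j=\sum_{l<j}\theta^l\chi_{\tau_l}$, so that $\Xi_0=0$. We construct vectors $y^j$ with $|y^{j+1}-y^j|\le\theta^j$ and infinite sets $I_j\subset\mathbb N$ such that
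\begin{equation}\label{eq:induction}
H(y^j)\le4n\Lambda\theta^j,\qquad v_i^m\le y_i^j+\Xi_j\ \text{ in }\HH_T\quad\text{for all $i$ and all }m\in I_j.
\end{equation}

Let $y^0=(1,\dots,1)$ and $I_0=\mathbb N$. Then $H(y^0)\le H(v^m(X))+2n\Lambda$, so $H(y^0)\le2n\Lambda$ by \eqref{eq:relation}. Suppose that \eqref{eq:induction} holds for $j$.

\emph{Case 1: $H(y^j)\le4n\Lambda\theta^{j+1}$.} We take $y^{j+1}=y^j$ and $I_{j+1}=I_j$.

\emph{Case 2: $H(y^j)>4n\Lambda\theta^{j+1}$.} For $m\in I_j$ define
\[
w_i^m=\theta^{-j}\big(y_i^j+\Xi_j-v_i^m\big)\ge0.
\]
By Lemma \ref{lem:special} these functions satisfy \eqref{eq:super} with $\kappa=\theta^{-j}(1+C\sum_{l<j}\theta^l/\tau_l)$ and with $\theta^{-j}f$ in place of $f$. By \eqref{eq:rho} and the choice of $q$, we have $\tau(\rho(\tau)/\tau)^{1/q}\le C_*\tau^{1/2}$. Since $\tau_j\le\eps^{j-l}\tau_l$ and $\tau_j\le4^{-j}t_*$,
\[
e_{\tau_j}\le C\sum_{l<j}(\eps/\theta)^{j-l}+C_*\theta^{-j}\tau_j^{1/2}\le C\eps+C_*t_*^{1/2}.
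\]
On $\mathcal N_m=\{\max_iw_i^m<1\}$ we have $v_i^m>y_i^j-\theta^j$ for all $i$, and so $H(v^m)\ge H(y^j)-n\Lambda\theta^j\ge\theta^j$. By \eqref{eq:relation} and Fatou's lemma,
\[
\limsup_{I_j\ni m\to\infty}G_{\tau_j}\one_{\mathcal N_m}(0)\le G_{\tau_j}\one_{\{|x|\ge\theta^j\}}(0)\le C_*\theta^{-2j}\tau_j\le C_*t_*.
\]
In the middle inequality we used $P_s\zeta(0)\le s\|L\zeta\|_\infty$ for $\zeta=|x|^2/(1+|x|^2)$.

Fix $\eps$ with $C\eps\le\delta/2$, and then $t_*$ with $C_*t_*^{1/2}\le\delta/2$. These choices do not depend on $j$, and $\eps$ does not depend on $c_0$ or $\mathsf M$. Corollary \ref{cor:growth} applies for all large $m\in I_j$. So there are an index $i$ and an infinite set $I_{j+1}\subset I_j$ such that $w_i^m+\chi_{\tau_j}\ge\delta$ for $m\in I_{j+1}$. This means that
\[
v_i^m\le y_i^j-\delta\theta^j+\Xi_{j+1}.
\]
Let $y^{j+1}$ be $y^j$ with its $i$th component lowered by $\delta\theta^j$. Then $H(y^{j+1})\le(4n\Lambda-\lambda\delta)\theta^j=4n\Lambda\theta^{j+1}$. This completes the induction.

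The limit $y=\lim y^j$ satisfies $H(y)\le0$. By \eqref{eq:induction}, \eqref{eq:chi-eucl} and the lower bound for $\tau_j$,
\[
\liminf_{m\to\infty}v_i^m(X)\le y_i+C\theta^j+C_*\eps^{-2Nj}|X|^2\quad\text{for every }j.
\]
For $0<|X|\le1$ take the largest $j$ with $(\theta\eps^{2N})^j\ge|X|^2$. This gives the claim with $\gamma=2\log\theta/\log(\theta\eps^{2N})$. For $X=0$ let $j\to\infty$, and for $|X|>1$ use $v_i^m\le y_i^0\le y_i+C$.
\end{proof}

\begin{theorem}\label{thm:holder}
Let $0<r\le1$ and $0\le f\in C(\bar Q_r)$. Let $u$ and $v$ be bounded on $\HH$, upper and lower semicontinuous respectively, and suppose that in $Q_r$
\[
u\le v,\qquad\partial_tu-\M^+u\le f,\qquad\partial_tv-\M^-v\ge-f.
\]
Then, with a structural exponent $\gamma\in(0,1)$,
\[
u(X)-v(Y)\le C_*(r)\big(\|u\|_\infty+\|v\|_\infty+\|f\|_{L^q(Q_r)}\big)|X-Y|^\gamma,\qquad X,Y\in Q_{r/2}.
\]
\end{theorem}

\begin{proof}
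We may assume that the sum of the three norms is $1$. Let $0\le\zeta\le2$ be smooth, with $\zeta=0$ in $Q_{r/2}$ and $\zeta=2$ in $\HH\setminus Q_{3r/4}$. Put
\[
v_1=\max\{u-\zeta,-1\},\qquad v_2=\max\{-v-\zeta,-1\}.
\]
Then $v_1+v_2\le0$ and $\partial_tv_i-\M^+v_i\le C_*(r)+f\one_{\bar Q_r}$ in all of $\HH$. Indeed, where $v_i>-1$ this follows from the hypotheses. Where $v_i=-1$, a test function $\varphi$ has a global minimum, so $\partial_t\varphi=0$ and $\M^+\varphi\ge0$.

Divide by a constant, move the origin to $Y$, and apply Lemma \ref{lem:iter} to a constant sequence with $H(y)=y_1+y_2$. We get $v_1(X)+v_2(Y)\le C_*(r)|X-Y|^\gamma$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (i). Part (b) is Theorem \ref{thm:holder} with $u=v$. In part (a), $U=e^{-t}u^+$ is bounded and satisfies $U+\partial_tU-\M^+U\le ef\one_{\bar Q_1}$ in $\HH$. So (a) follows from Theorem \ref{thm:ABP}.

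Assume (ii), and suppose that \eqref{S} fails. Then there are an index $i$ and a sequence of frequencies $\xi$, necessarily tending to infinity, along which
\[
R:=\big(|\Im\psi_i(\xi)|/(1+\Psi(\xi))\big)^{1/2}\to\infty.
\]
With $\bar a=(\Lambda+\lambda)/2$ and $\delta=(\Lambda-\lambda)/2>0$ we have $\M^+\varphi=\bar aL\varphi+\delta\sum_j|L_j\varphi|$. Let $\vartheta=\xi\cdot x-\bar a\,t\Im\psi(\xi)$. Since $L_j\cos\vartheta=-\Re\psi_j\cos\vartheta+\Im\psi_j\sin\vartheta$,
\[
\partial_t\cos\vartheta-\M^+\cos\vartheta\le(1+\Psi(\xi))\big(\Lambda-\delta R^2|\sin\vartheta|\big).
\]
Fix $\zeta\in C_c^\infty(Q_1)$ with $\max\zeta=1$ and put
\[
u=\zeta+\frac{\cos\vartheta-1}{R\,(1+\Psi(\xi))}.
\]
Then $u\le0$ outside $Q_1$ and $\sup u\to1$. Also $\partial_tu-\M^+u\le f:=(K-\delta R|\sin\vartheta|)^+$, with $K$ independent of $\xi$. The functions $f$ are bounded by $K$ and tend to zero in measure in $Q_1$. This contradicts (a), so \eqref{S} holds.

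Finally, let $u=\cos(\xi\cdot x)$. By \eqref{S}, $|\M^\pm u|$ is bounded by a constant times $1+\Psi(\xi)$. For large $\xi$ the $C^\gamma$ norm of $u$ is comparable to $|\xi|^\gamma$. So (b) gives \eqref{P} with $\sigma=\gamma$.
\end{proof}

\section{Existence of a solution}

In this section we apply the preceding results to functions that do not depend on $t$. The following lemma replaces the construction of boundary barriers.

\begin{lemma}\label{lem:boundary}
Let the $L_i$ be symmetric, let $\Omega$ be open and convex, and let $x_0\in\partial\Omega$. Suppose that $u\ge0$ is bounded and upper semicontinuous, $\M^+u\ge-K$ in $B_r(x_0)$ for some constant $K\ge0$, and $u=0$ in $B_r(x_0)\setminus\bar\Omega$. Then $u(x_0)=0$.
\end{lemma}

\begin{proof}
Let $x_0=0$ and choose a unit vector $e$ with $\bar\Omega\subset\{x\cdot e\le0\}$. Given $\eps>0$, decrease $r$ so that $r\le1$ and $u\le u(0)+\eps$ in $B_r$. For $0<s<r/4$ put
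\[
v(x)=u(0)+\eps-u(se-x).
\]
By symmetry, $\M^-v\le K$ in $B_{r/2}$. The points $x$ and $se-x$ cannot both lie in $\bar\Omega$, so $u\le v$ in $B_{r/2}$. By Theorem \ref{thm:holder}, $u(0)-\eps=u(0)-v(se)$ is at most $s^\gamma$ times a constant independent of $s$. Let $s\to0$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $K=\|g\|_\infty+\sup_{\alpha,\beta}\|f^{\alpha\beta}\|_\infty/c_*$. Let $\mathcal F$ be the set of continuous $u:\R^d\to[-K,K]$ with $\mathcal Iu\le0$ in $\Omega$ and $u\le g$ in $\Omega^c$. It is closed under finite maxima. It contains $-K+\zeta\cdot(g+K)$ for every continuous $0\le\zeta\le1$ that vanishes in $\Omega$. Hence $w=\sup_{u\in\mathcal F}u$ is lower semicontinuous and equals $g$ outside $\bar\Omega$. Its upper semicontinuous envelope $w^*$ satisfies $\mathcal Iw^*\le0$ in $\Omega$.

\emph{Step 1: $\mathcal Iw\ge0$ at every $x_0$ such that $x_0\in\Omega$ or $w(x_0)<g(x_0)$.} Suppose that $\varphi$ touches $w$ from below at such a point and $\mathcal I\varphi(x_0)<0$. Then $w(x_0)<K$. Otherwise $\varphi$ would attain its global maximum $K$ at $x_0$, which gives $\mathcal I\varphi(x_0)\ge0$.

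Subtract from $\varphi$ a small multiple of $|x-x_0|^2/(1+|x-x_0|^2)$ and a slowly varying cutoff as in \eqref{eq:flat}. We may then assume that $\varphi<w$ away from $x_0$ and that $\varphi\le-K-1$ outside a large ball. For small $r$ and all small $\delta>0$ we have $\mathcal I(\varphi+\delta)<0$ and $\varphi+\delta<K$ in $B_r(x_0)$, and $\varphi+\delta<g$ in $B_r(x_0)\setminus\Omega$. By lower semicontinuity we can also arrange that $\varphi+\delta<w$ outside $B_r(x_0)$. By compactness there is $u\in\mathcal F$ with $\varphi+\delta<u$ outside $B_r(x_0)$. Then $\max\{u,\varphi+\delta\}$ belongs to $\mathcal F$ and exceeds $w$ at $x_0$, a contradiction.

\emph{Step 2: interior regularity.} There is a constant $K_1$ such that $\M^+u\ge-K_1$ in $\Omega$ for all $u\in\mathcal F$, and $\M^-w\le K_1$ at the points considered in Step 1. Apply Theorem \ref{thm:holder} to $u\le w$ and take the supremum over $u\in\mathcal F$. This shows that $w\in C^\gamma_{\rm loc}(\Omega)$. So $w=w^*$ is a viscosity solution in $\Omega$. If $\Omega=\R^d$ we are done.

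\emph{Step 3: the boundary.} Let $x_0\in\partial\Omega$ and $\eps>0$. Choose $r$ so that $|g-g(x_0)|<\eps$ in $B_r(x_0)$, and put
\[
u_1=(w^*-g(x_0)-\eps)^+,\qquad u_2=(g(x_0)-\eps-w)^+.
\]
Both functions vanish in $B_r(x_0)\setminus\bar\Omega$. A nonnegative function satisfies $\M^+u\ge0$ at each of its zeros. For $u\in\mathcal F$, the function $(u-g(x_0)-\eps)^+$ vanishes in $B_r(x_0)\setminus\Omega$, so it is a subsolution of $\M^+(\cdot)\ge-K_1$ in all of $B_r(x_0)$. Hence $\M^+u_1\ge-K_1$ there. At points of $B_r(x_0)$ where $u_2>0$ we have $w<g$, so Step 1 gives $\M^+u_2\ge-K_1$ in $B_r(x_0)$.

By Lemma \ref{lem:boundary}, $u_1(x_0)=u_2(x_0)=0$. Letting $\eps\to0$, we find $w^*(x_0)\le g(x_0)\le w(x_0)$. Thus $w$ is continuous at $x_0$ and $w(x_0)=g(x_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EK}]
Theorem \ref{thm:exist} provides a solution. Let $u$ be any bounded viscosity solution. Theorem \ref{thm:ABP} with $F=0$, applied to $\pm u$, gives $|u|\le1$. By Lemma \ref{lem:visc}(ii) and (iii) applied to $-u$,
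\begin{equation}\label{eq:distr}
L_{a^\alpha}u+f^\alpha\le u\quad\text{in the sense of distributions, for every }\alpha.
\end{equation}

\emph{Step 1: differences of $u$.} Let $\Pi$ be convolution with a probability measure. We claim that $v=u-\Pi u$ satisfies
\begin{equation}\label{eq:diff}
v-\M^+v\le\kappa_\Pi:=\sup_\alpha\|f^\alpha-\Pi f^\alpha\|_\infty,\qquad v\le\kappa_\Pi.
\end{equation}
Let $\Pi_\eps$ be $\Pi$ composed with a mollification. By \eqref{eq:distr}, $L_{a^\alpha}\Pi_\eps u+\Pi_\eps f^\alpha\le\Pi_\eps u$ classically. If $\varphi$ touches $u-\Pi_\eps u$ from above, then $\varphi+\Pi_\eps u$ touches $u$ from above, and \eqref{eq:bellman} gives $\varphi-\M^+\varphi\le\kappa_{\Pi_\eps}$ at the contact point. Letting $\eps\to0$ we get the first inequality. The second follows from Theorem \ref{thm:ABP}.

Take for $\Pi$ a translation, and then the average of two opposite translations. We find that $u$ is Lipschitz and semiconvex, with constants $C_*$. Let $\Gamma$ be the set of points where $u$ has a second order expansion; it has full measure. Define $v_i=-L_iu$ on $\Gamma$. Taking $\Pi=P_h^i$ in \eqref{eq:diff}, we see that $v_i^h=(u-P_h^iu)/h$ satisfies
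\[
v_i^h-\M^+v_i^h\le C_*,\qquad v_i^h\le C_*.
\]
By Lemma \ref{lem:visc}(i), $v_i^h\to v_i$ on $\Gamma$, and
\begin{equation}\label{eq:pointwise}
u+\inf_\alpha\{a^\alpha\cdot v-f^\alpha\}=0\quad\text{on }\Gamma.
\end{equation}
Since all $v_i$ are bounded above, \eqref{eq:pointwise} shows that $v_i\ge-K$ on $\Gamma$, with $0\le K\le C_*$.

\emph{Step 2: H\"older continuity on $\Gamma$.} The functions $V_i^m=\max\{v_i^{1/m},-K\}$ are uniformly bounded, satisfy $\M^+V_i^m\ge-C_*$, and converge to $v_i$ on $\Gamma$. Fix $x_0\in\Gamma$ and let
\[
H(y)=u(x_0)+\inf_\alpha\{a^\alpha\cdot y-f^\alpha(x_0)\}.
\]
Then \eqref{eq:H} holds with $n=k$. By \eqref{eq:pointwise}, $H(v(x_0))=0$ and $H(v(x))\le C_*|x-x_0|$ on $\Gamma$. After dividing by a constant, Lemma \ref{lem:iter} gives $y$ with $H(y)\le0$ and
\[
v_i(x)\le y_i+C_*|x-x_0|^{\gamma'},\qquad x\in\Gamma.
\]
In particular $v_i(x_0)\le y_i$ for all $i$. Since $H(y)\le H(v(x_0))$, \eqref{eq:H} forces $y=v(x_0)$. Exchanging $x$ and $x_0$, we see that $v_i$ extends to a function in $C^{\gamma'}(\R^d)$. By continuity, \eqref{eq:pointwise} then holds everywhere.

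\emph{Step 3: there is no singular part.} By Lemma \ref{lem:visc}(ii), the distributions $m_i=L_iu+v_i$ are nonnegative measures. By \eqref{eq:distr},
\[
\lambda\sum_im_i\le u+a^\alpha\cdot v-f^\alpha\quad\text{for every }\alpha.
\]
Given a point and $\eps>0$, by \eqref{eq:pointwise} we can choose $\alpha$ so that the right side is less than $\eps$ near that point. Hence $m_i=0$, and $L_iu=-v_i$ in the sense of distributions.
\end{proof}

\appendix
\section{Appendix}

We prove Theorem \ref{thm:ABP} by duality. The scheme of Steps 1 and 3 below is that of \cite{LM,HZ1}. For symmetric jumps, related two-point inequalities are in \cite[Section 2]{HZ2}. Step 2 is where \eqref{S} enters. In this Appendix $C$ depends only on $k,\lambda,\Lambda,S$; in particular it does not depend on $p\in(1,2]$. A star denotes the adjoint.

\begin{lemma}\label{lem:adjoint}
Assume that $L_i\varphi=\int[\varphi(\cdot+z)-\varphi]\,\nu_i(dz)$ with finite measures $\nu_i$, and that \eqref{S} holds; \eqref{P} is not assumed. Let $a:(0,\infty)\times\R^d\to[\lambda,\Lambda]^k$ be Borel, let $\mu_0\in L^1\cap L^\infty$ be positive, and let $\mu$ solve
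\begin{equation}\label{eq:FP}
\partial_t\mu+\mu=\sum_iL_i^*(a_i\mu),\qquad\mu(0)=\mu_0.
\end{equation}
There is $p_0=p_0(k,\lambda,\Lambda,S)\in(1,2]$ such that, for $1<p\le p_0$,
\[
\int_0^\infty\|\mu(t)\|_p^p\,dt\le C\int_0^1\|P_s^*\mu_0\|_p^p\,ds.
\]
\end{lemma}

\begin{proof}
Equation \eqref{eq:FP} is a linear ODE with bounded operators on $L^1\cap L^\infty$, and its solution is positive. For $s\ge0$ put
\[
\mu^s=P_s^*\mu,\qquad a_i^s=P_s^*(a_i\mu)/\mu^s\in[\lambda,\Lambda].
\]
Convolutions commute, so $(\mu^s,a^s)$ solves \eqref{eq:FP} with initial value $P_s^*\mu_0$. From now on we drop the superscript $s$. A prime means evaluation at $(t,x+z)$ instead of $(t,x)$. Fix $T<\infty$ and write
\[
\langle\Theta\rangle_i=\int_0^T\!\!\iint\Theta\,\nu_i(dz)\,dx\,dt,\qquad\langle\Theta\rangle=\sum_i\langle\Theta\rangle_i.
\]
Thus $\langle\Theta'-\Theta\rangle_i=0$ for every integrable $\Theta(t,x)$. Define
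\[
r=\mu^{p/2},\qquad m=\min\{r,r'\},\qquad J=\mu^p-p\mu\mu'^{\,p-1}+(p-1)\mu'^{\,p}.
\]
The weighted arithmetic--geometric mean inequality gives $p\mu\mu'^{\,p-1}\le(2-p)r^2+2(p-1)rr'$, that is,
\begin{equation}\label{eq:J}
J\ge(p-1)(r'-r)^2.
\end{equation}
We shall compare the finite quantities
\[
\mathcal E(s)=\int_0^T\!\!\int\mu^p\,dx\,dt,\qquad\mathcal J(s)=\langle J\rangle,\qquad\mathcal D(s)=\langle m^2|a'-a|^2\rangle.
\]

\emph{Step 1: dissipation along the flow.} The vector $U=(\mu,a\mu)$ solves $\partial_sU=L^*U$. If $\Phi$ is smooth for $\mu>0$ and homogeneous of degree $p$, then
\[
-\frac d{ds}\int_0^T\!\!\int\Phi(U)\,dx\,dt=\big\langle\Phi(U)-\Phi(U')-D\Phi(U')\cdot(U-U')\big\rangle.
\]
For $\Phi=\mu^p$ this reads $-d\mathcal E/ds=\mathcal J\ge0$. For $\Phi=\mu^{p-2}|a\mu|^2=\mu^p|a|^2$, the expression in brackets equals
\[
\mu\mu'^{\,p-1}|a'-a|^2+|a|^2J+(p-1)\big(|a'|^2-|a|^2\big)\mu'^{\,p-1}(\mu'-\mu).
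\]
We have $\mu\mu'^{\,p-1}\ge m^2$ and
\[
\mu'^{\,p-1}|\mu'-\mu|\le|r'^2-r^2|=2m|r'-r|+(r'-r)^2.
\]
By Young's inequality and \eqref{eq:J}, the expression is therefore at least $\frac12m^2|a'-a|^2-CJ$. Integrating in $s$, we obtain
\begin{equation}\label{eq:carleson}
\int_0^1\mathcal D(s)\,ds\le C\mathcal E(0).
\end{equation}

\emph{Step 2: a commutator estimate.} Let $K=4kS/\lambda$, fix $i$, and put $V=re^{\ii Ka_i}$. By Plancherel's theorem and \eqref{S},
\[
\big|\langle rr'\sin(K(a_i'-a_i))\rangle_i\big|=\Big|\Im\int_0^T\!\!\int\bar VL_iV\,dx\,dt\Big|\le S\big(\mathcal E+\langle|V'-V|^2\rangle\big).
\]
Now $|V'-V|^2\le(r'-r)^2+K^2rr'|a'-a|^2$, and $|y-K^{-1}\sin Ky|\le Ky^2$ for real $y$. Hence
\[
\big|\langle rr'(a_i'-a_i)\rangle_i\big|\le\frac\lambda{4k}\big(\mathcal E+\langle(r'-r)^2\rangle\big)+C\langle rr'|a'-a|^2\rangle.
\]
Since $rr'=m^2+m|r'-r|$ and $a$ is bounded, Young's inequality gives
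\begin{equation}\label{eq:comm}
\sum_i\big|\langle rr'(a_i'-a_i)\rangle_i\big|+\big\langle m|r'-r|\,|a'-a|\big\rangle\le\frac\lambda2\big(\mathcal E+\langle(r'-r)^2\rangle\big)+C\mathcal D.
\end{equation}

\emph{Step 3: the energy inequality.} Multiply \eqref{eq:FP} by $p\mu^{p-1}$, integrate, and discard the term at time $T$. We have
\[
p\mu(\mu^{p-1}-\mu'^{\,p-1})=J+(p-1)(r^2-r'^2),\qquad\langle a_i(r^2-r'^2)\rangle_i=\langle(a_i'-a_i)r'^2\rangle_i.
\]
It follows that
\[
p\,\mathcal E+\sum_i\big\langle a_iJ+(p-1)(a_i'-a_i)r'^2\big\rangle_i\le\|P_s^*\mu_0\|_p^p.
\]
Write $r'^2=\omega+rr'+m(r'-r)$, where $\omega=[(r'-r)^+]^2$. By \eqref{eq:J},
\[
a_iJ+(p-1)(a_i'-a_i)\omega=a_i\big[J-(p-1)\omega\big]+a_i'(p-1)\omega\ge\lambda J.
\]
The other two terms are controlled by \eqref{eq:comm}. Using \eqref{eq:J} once more, we get
\[
\mathcal E(s)+\frac\lambda2\mathcal J(s)\le\|P_s^*\mu_0\|_p^p+C(p-1)\mathcal D(s).
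\]
Integrate over $s\in(0,1)$. We have $\int_0^1\mathcal E\ge\mathcal E(1)$ and $\int_0^1\mathcal J=\mathcal E(0)-\mathcal E(1)$. So \eqref{eq:carleson} yields
\[
\frac\lambda2\mathcal E(0)\le\int_0^1\|P_s^*\mu_0\|_p^p\,ds+C(p-1)\mathcal E(0).
\]
Choose $p_0$ with $C(p_0-1)\le\lambda/4$ and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ABP}]
The operators $L_i^h=(P_h^i-1)/h$ have the form required in Lemma \ref{lem:adjoint}. Their symbols $\psi_i^h=(1-e^{-h\psi_i})/h$ satisfy
\[
|\Im\psi_i^h|\le\min\{|\Im\psi_i|,h^{-1}\},\qquad\Psi^h:=\sum_i\Re\psi_i^h\ge\frac{1-e^{-h\Psi}}h\ge\frac12\min\{\Psi,h^{-1}\}.
\]
So they satisfy \eqref{S} with constant $2S$. Let $q_0$ be the exponent conjugate to $p_0(k,\lambda,\Lambda,2S)$.

Suppose first that $u$ is smooth with bounded derivatives, so that $L_i^hu\to L_iu$ uniformly as $h\to0$. Fix $t_0<T$ and choose a Borel function $a(t,x)$ with $L_au=\M^+u$ at $(t_0-t,x)$. Let $\mu_0$ be a Gaussian probability density, and let $\mu$ solve \eqref{eq:FP} for the operators $L_i^h$. Then $\int\mu(t)\,dx=e^{-t}$. Differentiating $\int\mu(t,x)u(t_0-t,x)\,dx$, we obtain
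\begin{align*}
\int\mu_0\,u(t_0,\cdot)\,dx&=\int_0^\infty\!\!\int\mu(t,x)\,\big(u+\partial_tu-L_a^hu\big)(t_0-t,x)\,dx\,dt\\
&\le\kappa+o(1)+\|\mu\|_{L^p((0,\infty)\times\R^d)}\|F\|_q.
\end{align*}
Let $\mu_{0,s}^h$ be the evolution of $\mu_0$ for time $s$ under the adjoint of $\sum_iL_i^h$. It is a probability density, so H\"older's inequality gives $\|\mu_{0,s}^h\|_p^p\le\|\mu_{0,s}^h\|_2^{2(p-1)}$. Moreover $\|\mu_{0,s}^h\|_2\le\|\mu_0\|_2$, and
\[
\lim_{h\to0}\|\mu_{0,s}^h\|_2^2=(2\pi)^{-d}\int e^{-2s\Psi}|\hat\mu_0|^2d\xi\le\rho(s).
\]
We apply Lemma \ref{lem:adjoint}, let $h\to0$, and then let $\mu_0$ concentrate at a point. This proves \eqref{eq:ABP} for smooth $u$.

Now let $u$ be bounded, Lipschitz and semiconvex, and fix $X\in\HH_{T'}$ with $T'<T$. For the mollifications $u_\eps$ put
\[
F_\eps=(u_\eps+\partial_tu_\eps-\M^+u_\eps-\kappa)^+\quad\text{in }\HH_{T'}.
\]
By Lemma \ref{lem:visc}(ii), $F_\eps\le K$ for some constant $K$, and $\limsup_{\eps\to0}F_\eps\le F$ a.e. Let $0\le\zeta\le1$ be smooth on $\R^{1+d}$, equal to $0$ near the origin and to $1$ outside the unit ball. By \eqref{eq:flat}, the function $U=u_\eps-K\zeta(\cdot/R)$ satisfies
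\[
U+\partial_tU-\M^+U\le\kappa+o(1)+F_\eps\one_{\{|\cdot|<R\}},
\]
where $o(1)\to0$ as $R\to\infty$, uniformly in $\eps$. Apply the smooth case to $U$ at $X$, let $\eps\to0$, and then let $R\to\infty$. This gives \eqref{eq:ABP}. The statement for viscosity subsolutions follows from Lemma \ref{lem:visc}(iii).
\end{proof}

\end{document}
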